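\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ell}{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{Theorem}{section}

\begin{document}
\title[Counting trajectories in polygons and polyhedra]{Counting billiard trajectories between two points in arbitrary polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every Euclidean polygon, rational or not, the number of billiard trajectories joining two points has exact quadratic asymptotics for almost every pair of points. In every polyhedron in $\R^3$ it has exact cubic asymptotics. Trajectories can be counted by length or by number of bounces, and the constants are explicit. As an application, every convex polygon has at least cubic complexity once two generic boundary points are added to its corners. The proof combines a velocity averaging estimate with a smoothing operator adapted to the corners.
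\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

\subsection{Billiards and complexity}
Let $Q\subset\R^d$ be a polygon ($d=2$) or a polyhedron ($d=3$), by which we mean a finite union of $d$-simplices with connected interior. A billiard trajectory reflects in the $(d-1)$-dimensional faces of $Q$ and stops if it meets a face of lower dimension. The sequences of faces hit by trajectories form the billiard language $\Ell(Q)$, and the \emph{complexity} $\rho(Q,t)$ counts its words of length $t$.

For interior points $x,y\in Q$, let $N_\cG(x,y,L)$ be the number of trajectories from $x$ to $y$ of length at most $L$. Let $N_\cC(x,y,t)$ be the number with at most $t$ bounces. By unfolding, a word codes at most one trajectory from $x$ to $y$, so $N_\cC$ is the growth function of the part of $\Ell(Q)$ that joins $x$ to $y$.

Let $G_Q\subset O(d)$ be the closed group generated by the linear parts of the reflections in the faces, and let $dg$ be its Haar probability measure. Write $|F|$ and $n_F$ for the $(d-1)$-volume and unit normal of a face $F$, and put
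\begin{equation}\label{eq:omegaQ}
\ell_\cR(z)=\frac1{2\vol Q}\sum_F|F|\int_{G_Q}|\langle gz,n_F\rangle|\,dg,
\qquad \Omega_Q=\{z\in\R^d:\ell_\cR(z)\le1\}.
\end{equation}
For rational polygons these are versions of the regularized length and its unit ball introduced by Athreya--Hubert--Troubetzkoy~\cite{AHT}. Our main result requires no assumption on $Q$.

\begin{Theorem}\label{theorem:main}
Let $Q\subset\R^d$ be any polygon or polyhedron, $d\in\{2,3\}$, and let $B^d$ be the unit ball. For Lebesgue almost every $(x,y)\in Q\times Q$,
\[
\lim_{L\to\infty}\frac{N_\cG(x,y,L)}{L^d}=\frac{\vol B^d}{\vol Q},
\qquad
\lim_{t\to\infty}\frac{N_\cC(x,y,t)}{t^d}=c_Q:=\frac{\vol\Omega_Q}{\vol Q}.
\]
\end{Theorem}

\paragraph*{\bf Explicit constants} The constant $c_Q$ is elementary to compute.

\begin{Cor}\label{cor:constants}
If $Q$ is an irrational polygon (that is, $G_Q$ is infinite) with area $A$ and perimeter $P$, then $c_Q=\pi^3A/P^2$. If $Q$ is a polyhedron with volume $V$ and surface area $S$, and $G_Q=O(3)$, then $c_Q=256\pi V^2/(3S^3)$. For the regular $N$-gon $P_N$,
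\[
c_{P_N}=\sigma_N\frac{N^2}4\sin^2\frac\pi N,\qquad
\sigma_N=\begin{cases}1&N\text{ even},\\[2pt] \dfrac{4\cos(\pi/N)}{(1+\cos(\pi/N))^2}&N\text{ odd}.\end{cases}
\]
\end{Cor}

\paragraph*{\bf Cubic complexity} Given points $x,y$ on the boundary of a polygon, declare them to be two further corners, so that the pieces into which they cut the sides receive different letters. Let $\rho_{x,y}(Q,t)$ be the complexity of the resulting language.

\begin{Theorem}\label{theorem:cubic}
Let $Q$ be any convex polygon. For almost every $(x,y)\in\partial Q\times\partial Q$,
\[
\liminf_{t\to\infty}\frac{\rho_{x,y}(Q,t)}{t^3}\ge\frac{c_Q}6 .
\]
\end{Theorem}

\paragraph*{\bf History and prior results} Precise counting results have mostly concerned rational polygons, where the $SL(2,\R)$-action on translation surfaces is available. Masur~\cite{Masur1,Masur2} bounded the number of trajectories between corners above and below by quadratic functions. Cassaigne--Hubert--Troubetzkoy~\cite{CHT} deduced that $\rho(Q,t)$ has cubic order. Veech~\cite{Veech} found exact asymptotics for lattice polygons, and \cite{AHT} obtained them for the count by bounces, and hence for $\rho(Q,t)$. For general rational polygons, Eskin--Mirzakhani--Mohammadi~\cite{EMM} proved asymptotics after averaging over $\log L$.

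\paragraph*{\bf Irrational polygons and polyhedra} In these cases there is no such action. Katok~\cite{Katok} proved subexponential growth for all polygons, and Scheglov~\cite{Scheglov} gave an explicit bound for almost all triangles. Krueger--Nogueira--Troubetzkoy~\cite{KNT} found cubic complexity along subsequences for generic polygons. A cubic lower bound is expected in general; see Gutkin's survey~\cite{Gutkin}.

The \emph{average} of $N_\cG(x,y,L)$ over $y$ is exactly $L^d\vol B^d/\vol Q$. Gutkin--Rams~\cite{GR} used identities of this kind to get almost everywhere upper bounds of order $L^{2+\eps}$ in polygons. In room acoustics, $4\pi L^3/(3\vol Q)$ is the classical formula for the number of echoes~\cite{Kuttruff}. It is a lattice point count for rectangular rooms and is used heuristically for other shapes. Theorem~\ref{theorem:main} proves it for every polyhedral room and almost every source and receiver. We know of no earlier exact asymptotics for point-to-point counting in an irrational polygon.

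\paragraph*{\bf Scope} The endpoints in our theorems are generic. The argument does not reach the true corners of $Q$, so it does not give asymptotics for $\rho(Q,t)$ itself. It also stops at dimension three.

\subsection{Flat complexes}
A \emph{flat complex} is a finite simplicial complex $\overline M$ made of Euclidean $d$-simplices, in which every $(d-1)$-simplex (or \emph{facet}) lies in exactly two $d$-simplices. Let $\Sigma$ be its $(d-2)$-skeleton. Then $M=\overline M\setminus\Sigma$ is a flat manifold, which we assume to be connected. Compact translation surfaces and doubles of polyhedra are examples.

Fix a set $\cC$ of facets. A geodesic segment $\gamma$ in $M$ has a length $\ell(\gamma)$, initial and final unit tangent vectors $v_\gamma,v'_\gamma$, and a \emph{combinatorial length} $\ell_\cC(\gamma)$, the number of times it crosses $\cC$. Put $z_\gamma=\ell(\gamma)v_\gamma$. Let $G$ be the closure of the holonomy group at $x\in M$, and for $z\in T_xM$ define
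\begin{equation}\label{eq:reg}
\ell_\cR(z)=\frac1{\vol M}\sum_{F\in\cC}|F|\int_G|\langle gz,n_F\rangle|\,dg ,
\end{equation}
where $n_F$ is transported to $x$ along any path. The billiard theorems come from the following equidistribution statement.

\begin{Theorem}\label{theorem:flat}
Let $M$ be as above, with $d\in\{2,3\}$.
\begin{enumerate}
\item[(i)] For almost every $(x,y)\in M\times M$ and every $f\in C_c(T_xM\times[0,\infty))$,
\begin{equation}\label{eq:flat}
\lim_{L\to\infty}\frac1{L^d}\sum_{\gamma:x\to y}f\Big(\frac{z_\gamma}L,\frac{\ell_\cC(\gamma)}L\Big)
=\frac1{\vol M}\int_{T_xM}f(z,\ell_\cR(z))\,dz .
\end{equation}
\item[(ii)] Let $d=2$ and let $I,I'$ be geodesic segments. For almost every $(x,y)\in I\times I'$ and every such $f\ge0$, the lower limit of the left side of \eqref{eq:flat} is at least the right side.
\end{enumerate}
\end{Theorem}

\paragraph*{\bf Organization} After some preliminaries in \S\ref{sec:background}, we derive Theorems~\ref{theorem:main} and~\ref{theorem:cubic} from Theorem~\ref{theorem:flat} in \S\ref{sec:billiards}. The smoothing operator is built in \S\ref{sec:smoothing} and used to prove Theorem~\ref{theorem:flat} in \S\ref{sec:proof}. The constants are computed in \S\ref{sec:constants}.

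\section{Geodesic flows on flat complexes}\label{sec:background}

\paragraph*{\bf Notation} Let $SM$ be the unit tangent bundle and $\varphi_u$ the geodesic flow. The flow preserves $dm=dx\,dv$, where $dv$ is the probability measure on the sphere. Norms and inner products refer to $L^2(m)$ unless indicated. For $\omega\in SM$, let $\dist(\omega)$ be the distance in $\overline M$ from its base point to $\Sigma$. The letter $C$ denotes constants depending only on $M$ and on data fixed in the discussion.

\begin{lemma}\label{lemma:basic}
A geodesic of length $\ell$ crosses at most $C(1+\ell)$ facets. The flow is defined for all time almost everywhere, and for $0<r\le T$,
\begin{equation}\label{eq:near}
m\Big\{\omega:\min_{|u|\le T}\dist(\varphi_u\omega)\le r\Big\}\le CTr .
\end{equation}
\end{lemma}

\begin{proof}
By compactness, every sufficiently short geodesic lies in the open star of a vertex. After developing, it is seen from that vertex under an angle less than $\pi$. It therefore projects to a geodesic of length less than $\pi$ in the link. For $d=2$ this bounds the number of crossings. For $d=3$, repeat the argument in the link, which is a spherical complex of dimension two.

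Thus a geodesic can be continued until it hits $\Sigma$. At each point, the directions which hit $\Sigma$ lie in countably many hypersurfaces.

The second smallest barycentric coordinate is a Lipschitz function on $\overline M$ vanishing on $\Sigma$. Hence $m\{\dist\le r\}\le Cr^2$. An orbit counted in \eqref{eq:near} spends time at least $r$ in $\{\dist\le2r\}$ during $[-2T,2T]$. Invariance of $m$ now gives \eqref{eq:near}.
\end{proof}

\paragraph*{\bf Frames} Let $FM$ be the bundle of orthonormal frames $(x,e_1,\dots,e_d)$, with the product of volume and Haar probability measure. We regard functions on $SM$ as functions on $FM$ through $v=e_1$. Parallel translation along $e_i$ defines a vector field $X_i$. These fields commute and preserve the measure, and $X=X_1$ generates the geodesic flow. Put $\|\nabla f\|^2=\sum_i\|X_if\|^2$. Let $\cW$ be the space of compactly supported $f\in L^2(SM)$ whose weak derivatives $X_if$ all lie in $L^2$.

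\paragraph*{\bf Parallel functions} A function on $SM$ is \emph{parallel} if in each Euclidean chart it depends only on $v$. Such functions are invariant under the flow. Parallel $L^2$ functions correspond to $G$-invariant $L^2$ functions on one tangent sphere. The function $\ell_\cR$ is an example.

\paragraph*{\bf Ergodic theorems} We write $\bar f$ for the conditional expectation of $f$ on the flow-invariant sets, and
\[
f^\star=\sup_{T>0}\frac1{2T}\int_{-T}^T|f|\circ\varphi_u\,du .
\]
We use the mean ergodic theorem and the maximal ergodic inequality $\|f^\star\|_q\le C_q\|f\|_q$ for $q>1$.

\section{Billiards, doubling, and complexity}\label{sec:billiards}

In this section we assume Theorem~\ref{theorem:flat}. Triangulate $Q$ finely enough that its double along $\partial Q$ is a flat complex, and let $\cC$ consist of the boundary facets. Then $\vol M=2\vol Q$, and $G$ is the closed subgroup of $G_Q$ generated by products of two reflections. Since $|\langle\cdot,n_F\rangle|$ is invariant under reflection in $F$, formulas \eqref{eq:omegaQ} and \eqref{eq:reg} agree. The normals span $\R^d$, so $\ell_\cR$ is a norm.

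\subsection{Proof of Theorem~\ref{theorem:main}}
An interior point $y$ has two copies $y^\pm$ in $M$. Trajectories from $x$ to $y$ correspond to geodesics from $x^+$ to $y^+$ or $y^-$, and bounces correspond to crossings of $\cC$. The only exceptions are trajectories meeting $\Sigma$, and for each $x$ these reach a null set of points $y$. Adding \eqref{eq:flat} for $y^+$ and $y^-$ replaces $1/\vol M$ by $1/\vol Q$.

We have $\ell_\cC\le C(1+\ell)$ by Lemma~\ref{lemma:basic}, and $\ell\le(1+\ell_\cC)\operatorname{diam}Q$. So, after rescaling, both counting problems concern compact sets whose boundaries are null for the limit measure. The limits are $\vol B^d/\vol Q$ and $\vol\Omega_Q/\vol Q$. \qed

\subsection{Proof of Theorem~\ref{theorem:cubic}}
Let $N(n)$ count the trajectories from $x\in\partial Q$ to $y\in\partial Q$ with at most $n$ intermediate bounces. Each corresponds to two geodesics in $M$. Theorem~\ref{theorem:flat}(ii) gives
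\begin{equation}\label{eq:boundary}
\liminf_{n\to\infty}N(n)/n^2\ge c_Q/4
\end{equation}
for almost every $(x,y)$.

Only countably many directions at $x$ lead, forwards or backwards, to a corner of $Q$ or back to $x$. The same holds at $y$. Hence for almost every $(x,y)$, every trajectory through both points extends indefinitely and visits each of them exactly once.

\paragraph*{\bf Arrangements of lines} Fix a word $w\in\Ell(Q)$ of length $t\ge2$ and unfold along it, obtaining segments $E_1,\dots,E_t$ in the plane. Since $Q$ is convex, the trajectories coded by $w$ are the oriented lines crossing the interior of each $E_i$ in the prescribed sense. These conditions are linear in the homogeneous coordinates of a line, so they define an open convex set $P_w$ in the dual plane.

Each copy of $x$ or $y$ on some $E_i$ defines a line in the dual plane. Different regions of this arrangement in $P_w$ give different words of the refined language. Adding the lines one at a time shows that $P_w$ contains at least as many regions as crossing points.

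Every orbit segment with $t$ bounces which visits both $x$ and $y$ gives a crossing point. A trajectory from $x$ to $y$ with $n$ intermediate bounces lies in $t-1-n$ such segments, and so does its reverse. All these segments are distinct. Therefore
\[
\rho_{x,y}(Q,t)\ge2\sum_{n=0}^{t-2}N(n),
\]
and \eqref{eq:boundary} finishes the proof. \qed

\section{Smoothing along empty beams}\label{sec:smoothing}

\paragraph*{\bf Strategy} The angular average of a function is smooth when the product $\|Xf\|\,\|\nabla f\|$ is bounded. Averaging over a beam of length $\tau$ and width $\eps$ makes this product of order $(\tau\eps)^{-1}$. By \eqref{eq:near}, the beams which meet $\Sigma$ have measure of order $\tau\eps$. We will take $\tau\eps$ to be a small power of the scale under study, so that discarding these beams costs little and the regularity gained is still useful.

\subsection{Velocity averaging}
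For a Euclidean ball $U\subset M$ and $a\in C^\infty(S^{d-1})$, define
\[
\Pi_af(x)=\int a(v)f(x,v)\,dv,\qquad x\in U .
\]
The next statement is an averaging lemma in the sense of Golse--Lions--Perthame--Sentis~\cite{GLPS}. Its proof uses the raising and lowering operators of Guillemin--Kazhdan~\cite{GK}. The equality of their norms on flat surfaces was exploited by Forni~\cite{Forni} and Forni--Moll~\cite{FM}.

\begin{lemma}\label{lemma:averaging}
For $f\in\cW$, we have $\|\nabla\Pi_af\|_{L^2(U)}^2\le C_a\|Xf\|\,\|\nabla f\|$.
\end{lemma}

\begin{proof}
Fix $i\ge2$. Write $f=\sum_{k\in\Z}f_k$ for the Fourier decomposition under rotation of the pair $(e_1,e_i)$. The operators $D_\pm=\frac12(X_1\mp\sqrt{-1}X_i)$ shift the index by $\pm1$. They commute and satisfy $D_+^*=-D_-$. Integration by parts, justified by mollifying in charts, gives
\[
A_k:=\|D_+f_k\|^2=\|D_-f_k\|^2,\qquad \sum_kA_k<\infty .
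\]
Moreover,
\[
(X_1f)_k=D_+f_{k-1}+D_-f_{k+1},\qquad (X_if)_k=\sqrt{-1}\,(D_+f_{k-1}-D_-f_{k+1}).
\]
Hence $|A_{k-1}-A_{k+1}|\le\|(X_1f)_k\|\,\|(X_if)_k\|$. Telescoping and Cauchy--Schwarz give $A_k\le\|X_1f\|\,\|X_if\|$ for every $k$. Thus
\begin{equation}\label{eq:modes}
\sup_k\|(X_if)_k\|^2\le4\|Xf\|\,\|\nabla f\| .
\end{equation}

In the chart $U$ we have
\[
\nabla\Pi_af=\sum_{i=1}^d\int_{O(d)}a(e_1)\,e_i\,X_if .
\]
The first term has norm at most $C\|Xf\|$. For $i\ge2$, the function $a(e_1)e_i$ is smooth on $O(d)$, so the norms of its Fourier components are summable. Apply \eqref{eq:modes} to each component.
\end{proof}

\subsection{Empty beams}\label{subsec:beams}
Fix $0<\eps\le1\le\tau$. For $z=(z_1,z')\in\R\times\R^{d-1}$ put
\[
\|z\|_*=\big(z_1^2/\tau^2+|z'|^2/\eps^2\big)^{1/2}.
\]
For a frame $\omega$, let $\omega+z$ be its image under the time-one map of $\sum z_iX_i$. This map is injective and preserves measure wherever it is defined. Let $D(\omega)$ be the supremum of those $R$ such that $\omega+z$ is defined whenever $\|z\|_*<R$. It is a function on $SM$.

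\begin{lemma}\label{lemma:D}
We have $(\omega+z)+w=\omega+(z+w)$ when $\|z\|_*+\|w\|_*<D(\omega)$. Furthermore,
\[
|XD|\le\frac1\tau,\qquad|X_iD|\le\frac1\eps,\qquad \dist\ge\eps D,\qquad m\{D<R\}\le CR^2\tau\eps .
\]
\end{lemma}

\begin{proof}
The exponential map is a local isometry on the ellipsoid $\{\|z\|_*<D(\omega)\}$. This gives the addition rule and the inequality $D(\omega+z)\ge D(\omega)-\|z\|_*$. So $D$ is Lipschitz in the horizontal directions, with the stated bounds. The ellipsoid contains a ball of radius $\eps D(\omega)$, which gives $\dist\ge\eps D$.

Suppose that $\dist(\varphi_u\omega)>R\eps$ for $|u|\le R\tau$. The exponential maps along this segment fit together to a local isometry on the $R\eps$-neighborhood of its development. This neighborhood contains $\{\|z\|_*<R\}$, so $D(\omega)\ge R$. The measure bound now follows from \eqref{eq:near}.
\end{proof}

Let $\kappa(z)=\tau^{-1}\eps^{1-d}\kappa_0(\|z\|_*)$ be a smooth probability density supported in $\{\|z\|_*<1\}$, with $\kappa_0$ fixed. Let $\chi=\min(1,\max(0,D-2))$. Define
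\[
Sf(\omega)=\int f(\omega+z)\kappa(z)\,dz\quad\text{on }\{D>1\},
\]
\[
Bf=\chi\,Sf,\qquad Af=\int f\circ\varphi_{z_1}\,\kappa(z)\,dz .
\]
The operators $A$ and $B$ act on functions on $SM$ and have norm at most one on every $L^q$. The operator $A$ averages along the orbit, and $B$ averages over an empty beam around it.

\begin{lemma}\label{lemma:B}
For $f\in L^2(SM)$, we have $\|\Pi_aBf\|_{H^1(U)}\le C_a\big(1+(\tau\eps)^{-1/2}\big)\|f\|$.
\end{lemma}

\begin{proof}
By the addition rule, horizontal derivatives of $Sf$ fall on $\kappa$. Together with Lemma~\ref{lemma:D}, this shows that $Bf\in\cW$, with $\|XBf\|\le C\|f\|/\tau$ and $\|\nabla Bf\|\le C\|f\|/\eps$. Apply Lemma~\ref{lemma:averaging}.
\end{proof}

\subsection{Invariant functions}
To identify the limit we need the invariant functions of the flow. For rational polygons the following statement is a consequence of Kerckhoff--Masur--Smillie~\cite{KMS}. For irrational triangles it is the recent ergodicity theorem of~\cite{OpenAI}. We need it for all flat complexes and include a proof, but it is only an ingredient of our main result.

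\begin{Prop}\label{prop:invariant}
Every flow-invariant $f\in L^2(SM)$ is parallel.
\end{Prop}

\begin{proof}
By truncation we may assume $|f|\le1$. Fix $K\ge2$, put $\delta=K^{-3}$ and $\tau=\delta/\eps$, and let $\eps\to0$. Let
\[
\psi(R)=\min\Big(1,\max\Big(0,\frac{\log(R/2)}{\log K}\Big)\Big),\qquad g=\psi(D)\,Sf\in\cW .
\]
A dyadic decomposition and Lemma~\ref{lemma:D} give $\int\psi'(D)^2\,dm\le C\delta/\log K$.

On $\{D>2\}$, invariance gives $f(\omega+z)=f(\omega+z')$ almost everywhere for $\|z\|_*<1$, where $z'$ stands for $(0,z')$. Hence $XSf=0$ there. By continuity of translations in $L^2$,
\[
\eta:=\sup_{|z'|\le\eps}\big\|1_{\{D>2\}}\big(f(\cdot+z')-f\big)\big\|\longrightarrow0 .
\]
Since $\kappa$ has integral one and its derivatives have integral zero, both $Sf-f$ and $\eps\nabla Sf$ have $L^2$-norm at most $C\eta$ on $\{D>2\}$. Therefore
\[
\|Xg\|\le\frac C\tau\sqrt{\frac\delta{\log K}},\qquad
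\|\nabla g\|\le\frac C\eps\Big(\sqrt{\frac\delta{\log K}}+\eta\Big),\qquad
\|g-f\|\le C\big(\eta+K\sqrt\delta\big).
\]
For small $\eps$ we obtain $\|Xg\|\,\|\nabla g\|\le C/\log K$ and $\|g-f\|\le CK^{-1/2}$. Letting $K\to\infty$ in Lemma~\ref{lemma:averaging} shows that $\Pi_af$ is constant on $U$, for all $U$ and $a$.
\end{proof}

\paragraph*{\bf Two consequences} First, suppose $\psi(x,v)=\zeta(x)b(v)$ is supported in a chart, with $\int\zeta=1$. Let $\tilde b$ be the parallel function obtained by averaging $b$ over $G$. Then
\begin{equation}\label{eq:barpsi}
\bar\psi=\tilde b/\vol M .
\end{equation}

Second, let $J(\omega)$ be the number of crossings of $\cC$ by the orbit of $\omega$ during the time interval $[0,1)$, or until the orbit ends. It is bounded by Lemma~\ref{lemma:basic}. For bounded parallel $f$, the flux formula gives
\[
\int Jf\,dm=\sum_{F\in\cC}|F|\int|\langle v,n_F\rangle|f(v)\,dv=\int\ell_\cR f\,dm .
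\]
Hence
\begin{equation}\label{eq:barJ}
\bar J=\ell_\cR .
\end{equation}

\section{Counting geodesics}\label{sec:proof}

\paragraph*{\bf Strategy} The Laplace transform of the counting measure is the integral kernel of an averaging operator. After mollifying the kernel at a fixed scale, its convergence is the mean ergodic theorem. At scales much finer than the reciprocal of the length, mollifying changes almost nothing. The main step, Proposition~\ref{prop:scale}, shows that each intermediate scale $r$ contributes at most a power of $r$, uniformly in the length.

\subsection{The counting kernel}\label{subsec:kernel}
An \emph{endpoint family} $(U,\sigma,a)$ consists of a Euclidean ball $U$ whose triple $3U$ embeds in $M$, a measure $\sigma$ on $U$, and a weight $a\in C^\infty(S^{d-1})$. We allow two types.
\begin{enumerate}
\item[(I)] The measure $\sigma$ is Lebesgue measure on $U$. We put $a^*=1$.
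\item[(II)] Here $d=2$, the measure $\sigma$ is arclength on a diameter of $U$, and $a$ vanishes on the directions within some angle $2\theta_0>0$ of that diameter. We let $a^*$ be the indicator of the directions making angle at least $\theta_0$ with it.
\end{enumerate}
Fix two families $(U,\sigma,a)$ and $(U',\sigma',b)$ of the same type, and integers $s\ge1$, $t\ge0$. Put $h=s+tJ$, and let $H(\gamma)$ be the integral of $h$ along $\gamma$. By Lemma~\ref{lemma:basic},
\begin{equation}\label{eq:H}
H(\gamma)\ge\ell(\gamma),\qquad H(\gamma)=s\ell(\gamma)+t\ell_\cC(\gamma)+O(1).
\end{equation}
For $0<\lambda\le1$ define
\[
K_\lambda(x,y)=\frac{\lambda}{|S^{d-1}|}\sum_{\gamma:x\to y}a(v_\gamma)\,b(v'_\gamma)\,e^{-\lambda H(\gamma)}\,\ell(\gamma)^{1-d}.
\]
Write $\lambda_n=2^{-n}$.

\begin{Prop}\label{prop:kernel}
For $\sigma\times\sigma'$-almost every $(x,y)$,
\[
\lim_{n\to\infty}K_{\lambda_n}(x,y)=\Lambda:=\frac1{\vol M}\int\frac{a(v)\,\tilde b(v)}{s+t\,\ell_\cR(v)}\,dv .
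\]
\end{Prop}

\subsection{Proof of Theorem~\ref{theorem:flat}}
We assume Proposition~\ref{prop:kernel}. Fix weights $a_0,b$ with values in $[0,1]$, both equal to $1$ for type (I). Let $(x,y)$ satisfy the proposition for all $s,t$ and all $a=a_0P$, where $P$ is a monomial in $v$.

On $S^{d-1}\times[0,\infty)^2$, with coordinates $(v,\xi,\eta)$, consider
\[
\nu_n=\frac{\lambda_n}{|S^{d-1}|}\sum_{\gamma:x\to y}a_0(v_\gamma)\,b(v_\gamma')\,\ell(\gamma)^{1-d}\,
\delta_{(v_\gamma,\ \lambda_n\ell(\gamma),\ \lambda_n\ell_\cC(\gamma))}.
\]
Let $\nu$ be the image of $(\vol M)^{-1}a_0\tilde b\,dv\,d\xi$ under $(v,\xi)\mapsto(v,\xi,\xi\ell_\cR(v))$. The case $P=1$, $s=1$, $t=0$ shows that $\int e^{-\xi}d\nu_n$ is bounded. By \eqref{eq:H} and the proposition,
\[
\int P(v)e^{-s\xi-t\eta}\,d\nu_n\longrightarrow\int P(v)e^{-s\xi-t\eta}\,d\nu .
\]
Apply the Stone--Weierstrass theorem, in the variables $(v,e^{-\xi},e^{-\eta})$, to the finite measures $e^{-\xi}\nu_n$. It follows that $\nu_n\to\nu$ against compactly supported continuous functions.

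Test against $|S^{d-1}|\xi^{d-1}f(\xi v,\eta)$. This proves \eqref{eq:flat} along $L=2^n$, with the weight $a_0(v_\gamma)b(v'_\gamma)$ on the left and $(a_0\tilde b)(z/|z|)$ on the right. The dilates $f(\cdot/u)$ with $1\le u\le2$ form a uniformly compact family with supports in a common compact set. So convergence is uniform on them, and by homogeneity the limit holds for all real $L\to\infty$.

Covering $M$ by countably many balls gives (i). For (ii), cover the segments by diameters of balls, and let $a_0$ and $b$ increase to $1$ away from the tangential directions. Then $a_0\tilde b\to1$ in $L^1$. \qed

\subsection{The averaging operators}
For a bounded function $f$ on $SM$, let
\[
R_\lambda f=\lambda\int_0^\infty\exp\Big(-\lambda\int_0^uh\circ\varphi_{u'}\,du'\Big)\,f\circ\varphi_u\,du .
\]
Its adjoint $R_\lambda^*$ is given by the same formula for the reversed flow. Write $\|\cdot\|_h$ for the norm of $L^2(h\,dm)$, which is equivalent to $\|\cdot\|$.

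\begin{lemma}\label{lemma:R}
The following hold for $R_\lambda$, and for $R_\lambda^*$ with $X$ replaced by $-X$.
\begin{enumerate}
\item[(a)] $R_\lambda$ is positive, $R_\lambda h=1$, and $|R_\lambda f|\le2f^\star$.
\item[(b)] $R_\lambda Xg=\lambda(R_\lambda(hg)-g)$ when $g$ and $Xg$ are bounded.
\item[(c)] $R_\lambda f\to\bar f/\bar h$ in $L^2$ as $\lambda\to0$.
\item[(d)] For $\lambda\ge\lambda'$, we have $\|R_\lambda f-R_{\lambda'}f\|_h^2\le\|R_\lambda f\|_h^2-\|R_{\lambda'}f\|_h^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition and $h\ge1$. Part (b) is integration by parts in $u$.

The flow generated by $h^{-1}X$ preserves $h\,dm$ and has the same invariant sets as $\varphi$. If $T_w$ is its unitary group, then
\[
R_\lambda f=\lambda\int_0^\infty e^{-\lambda w}\,T_w(f/h)\,dw .
\]
The mean ergodic theorem gives (c). Part (d) follows from the spectral theorem and the following inequality for real $\xi$:
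\[
\Big|\frac\lambda{\lambda-i\xi}-\frac{\lambda'}{\lambda'-i\xi}\Big|^2
=\frac{\xi^2(\lambda-\lambda')^2}{(\lambda^2+\xi^2)(\lambda'^2+\xi^2)}
\le\frac{\lambda^2}{\lambda^2+\xi^2}-\frac{\lambda'^2}{\lambda'^2+\xi^2}.\qedhere
\]
\end{proof}

\paragraph*{\bf Mollified kernels} Let $\zeta$ be a smooth probability density supported in the unit ball, and put $\zeta_r=r^{-d}\zeta(\cdot/r)$. From now on $r$ is small in terms of the two families. Define functions on $SM$ by
\[
\phi^r_x(x',v)=\zeta_r(x'-x)\,a(v),\qquad \psi^r_y(y',v)=\zeta_r(y'-y)\,b(v).
\]
The exponential map is a local isometry, so polar coordinates give
\begin{equation}\label{eq:Kr}
K^r_\lambda(x,y):=\langle\phi_x^r,R_\lambda\psi_y^r\rangle=\iint\zeta_r(p)\,\zeta_r(q)\,K_\lambda(x+p,y+q)\,dp\,dq .
\end{equation}
By Lemma~\ref{lemma:R}(c), \eqref{eq:barpsi} and \eqref{eq:barJ},
\begin{equation}\label{eq:coarse}
\lim_{\lambda\to0}K_\lambda^r(x,y)=\Lambda\qquad\text{for each fixed }r,x,y .
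\end{equation}

\subsection{Fine scales}

\begin{lemma}\label{lemma:fine}
We have $\iint|K_\lambda-K_\lambda^r|\,d\sigma\,d\sigma'\le C(\lambda+r/\lambda)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Kr}, it suffices to prove the same bound for $K_\lambda(x+p,y+q)-K_\lambda(x,y)$, where $|p|,|q|\le r$ are fixed.

\emph{Mass bounds.} Give $\gamma$ the mass $a^*(v_\gamma)b^*(v'_\gamma)\ell(\gamma)^{1-d}$. Fix a starting point, a set $E$ of directions there, and an integer $T\ge1$. Consider the geodesics ending at $y+q$ with $v_\gamma\in E$ and $T-1<\ell(\gamma)\le T$. Their total mass, integrated against $d\sigma'(y)$, is at most $C|E|$.

For type (I) this is integration in polar coordinates. For type (II), the endpoint moves along the shifted diameter at speed at most $\ell(\gamma)/\sin\theta_0$ as the initial angle varies. Also, a geodesic crosses that diameter boundedly often per unit time, because it must leave $3U'$ between crossings. The change of variables formula gives the bound.

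Next, consider the pairs $(x,v)$ with $a^*(v)=1$ for which the orbit of $(x+p,v)$ comes within $3r$ of $\Sigma$ by time $T$. They have $\sigma\times dv$-measure at most $CTr$. For type (I) this is \eqref{eq:near}. For type (II), flow them for a short fixed time to get a set of comparable $m$-measure, and then apply \eqref{eq:near}.

Now multiply the mass by $\lambda e^{-\lambda\ell(\gamma)}$, sum over the geodesics from $x+p$ to $y+q$, and integrate against $d\sigma\,d\sigma'$. The result is $O(1)$. The geodesics of length at most $2$ contribute $O(\lambda)$, and those coming within $3r$ of $\Sigma$ contribute $O(r/\lambda)$. The same bounds hold for $p=q=0$.

\emph{Matching.} Suppose that a geodesic $\gamma$ from $x$ to $y$ stays at distance more than $2r$ from $\Sigma$. The convex $2r$-neighborhood of its development maps into $M$ by a local isometry. Moving the endpoints by $p$ and $q$ in this neighborhood produces a geodesic $\gamma'$ from $x+p$ to $y+q$ within distance $r$ of $\gamma$. This construction is reversible, so every unmatched geodesic on either side comes within $3r$ of $\Sigma$.

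For a matched pair with $\ell(\gamma)\ge1$, the lengths and the directions differ by $O(r)$. In the convex neighborhood the facets lift to complete hyperplane sections, and the combinatorial length counts those lifts of $\cC$ which separate the endpoints. So $\ell_\cC(\gamma')=\ell_\cC(\gamma)+O(1)$, and $H(\gamma')=H(\gamma)+O(1)$ by \eqref{eq:H}. The corresponding terms of the two sums therefore differ by at most $C(\lambda+r)\lambda e^{-\lambda\ell(\gamma)}$ times the mass of $\gamma$. The mass bounds complete the proof.
\end{proof}

\subsection{Intermediate scales}

\begin{Prop}\label{prop:scale}
For $r=2^{-j}$ with $j$ large,
\[
\iint\sup_{n\ge31j/32}\big|K^{r}_{\lambda_n}-K^{2r}_{\lambda_n}\big|\,d\sigma\,d\sigma'\le Cr^{1/32}.
\]
\end{Prop}

For the proof we use the operators $A$ and $B$ of \S\ref{subsec:beams} with
\[
\tau=r^{-15/16},\qquad\eps=r^{17/16},\qquad\tau\eps=r^{1/8}.
\]
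We need two lemmas. The first has an identical counterpart for $\psi_y$.

\begin{lemma}\label{lemma:bumps}
Let $\phi_x$ denote either $\phi_x^r$ or $\phi_x^{2r}$.
\begin{enumerate}
\item[(a)] Almost everywhere on $SM$,
\[
\frac1\tau\int\!\!\int_{-\tau}^\tau|\phi_x|\circ\varphi_u\,du\,d\sigma+\int|A\phi_x|\,d\sigma+\int|B^*\phi_x|\,d\sigma\le C .
\]
\item[(b)] The error $e_x=B^*\phi_x-A\phi_x$ satisfies $\int\|e_x^\star\|_1\,d\sigma\le Cr^{1/32}$.
\item[(c)] There are $\alpha,\beta>0$ with $\alpha\beta\le Cr^{1/24}$ and $\beta^2\le Cr^{-9/8}$ such that, for all $f\in L^2$,
\[
\|B^*\phi_x\|\le\beta,\qquad
\int|\langle B^*(\phi_x^r-\phi_x^{2r}),f\rangle|^2\,d\sigma\le\alpha^2\|f\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi(x',v)=a^*(v)\,r^{-d}\sigma(B(x',4r))$. Then
\[
\int|\phi_x(x'+p,v)|\,d\sigma(x)\le C\Phi(x',v)\qquad\text{for }|p|\le r .
\]
We claim that
\begin{equation}\label{eq:Phi}
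\int_0^1\Phi\circ\varphi_u\,du\le C .
\end{equation}
For type (I), $\Phi$ is bounded. For type (II), $\Phi\le C/r$, and an orbit makes boundedly many passages through its support per unit time, each lasting $O(r)$. This proves the claim.

Changing variables on the frame bundle gives
\begin{equation}\label{eq:Bstar}
\begin{aligned}
B^*\phi_x(\omega)&=\int(\chi\phi_x)(\varphi_{-z_1}\omega-z')\,\kappa(z)\,dz,\\
A\phi_x(\omega)&=\int\phi_x(\varphi_{-z_1}\omega)\,\kappa(z)\,dz .
\end{aligned}
\end{equation}
Here the translation by $z'$ takes place in the chart $3U$, and the integrands vanish outside that chart. The $z_1$-marginal of $\kappa$ is supported in $[-\tau,\tau]$ and bounded by $C/\tau$. So (a) follows from \eqref{eq:Phi}.

For (b), formula \eqref{eq:Bstar} gives $\|e_x\|_\infty\le Cr^{-d}$ and
\[
\|e_x\|_1\le C\eps/r+\int_{\{D<3\}}|\phi_x|\,dm .
\]
The function $D$ changes by at most $1$ in unit time. By invariance of $m$, \eqref{eq:Phi} and Lemma~\ref{lemma:D},
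\[
\int_{\{D<3\}}\Phi\,dm\le\int_{\{D<4\}}\int_0^1\Phi\circ\varphi_u\,du\,dm\le C\tau\eps .
\]
Hence $\int\|e_x\|_1\,d\sigma\le Cr^{1/16}$. The maximal inequality with $q=100/99$ and H\"older's inequality now yield
\[
\int\|e_x^\star\|_1\,d\sigma\le C\int\|e_x\|_1^{0.99}\,\|e_x\|_\infty^{0.01}\,d\sigma\le Cr^{0.99/16-0.03}\le Cr^{1/32}.
\]

For (c), put $g=\Pi_aBf$ on $2U$. Lemma~\ref{lemma:B} gives $\|g\|_{H^1}\le Cr^{-1/16}\|f\|$, and
\[
\langle B^*\phi^r_x,f\rangle=\int\zeta_r(x'-x)\,g(x')\,dx' .
\]
Since $d\le3$, the space $H^1$ embeds in $L^6$. As $\|\zeta_r\|_{6/5}=Cr^{-d/6}$, we may take $\beta=Cr^{-d/6-1/16}$.

The function $\zeta_r-\zeta_{2r}$ has integral zero, so the Poincar\'e inequality gives
\[
|\langle B^*(\phi_x^r-\phi_x^{2r}),f\rangle|^2\le Cr^{2-d}\int_{B(x,2r)}|\nabla g|^2 .
\]
Integrating against $\sigma$, we may take $\alpha=Cr^{1-1/16}$ for type (I) and $\alpha=Cr^{1/2-1/16}$ for type (II). Thus $\alpha\beta$ is at most $Cr^{3/8}$ in the first case and $Cr^{1/24}$ in the second.
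\end{proof}

Part (c) is the step of the counting argument that fails for $d\ge4$. The second lemma is a form of the Rademacher--Menshov chaining argument.

\begin{lemma}\label{lemma:chaining}
Let $f_n$ and $g_x$ be vectors of norm at most $\beta$ in a Hilbert space. Suppose that $\|f_n-f_{n'}\|^2\le\|f_n\|^2-\|f_{n'}\|^2$ for $n\le n'$, and that $\int|\langle g_x,f\rangle|^2d\sigma\le\alpha^2\|f\|^2$ for all $f$. Then for every integer $k\ge1$,
\[
\int\sup_n|\langle g_x,f_n\rangle|\,d\sigma\le C\big(k\alpha\beta+2^{-k}\beta^2\big),
\]
where $C$ depends only on the total mass of $\sigma$.
\end{lemma}

\begin{proof}
For $0\le i\le k$, partition $[0,\beta^2]$ into $4^i$ equal intervals, with nested partitions. Let $p_i(n)$ be the least $n'$ such that $\|f_{n'}\|^2$ and $\|f_n\|^2$ lie in the same interval of the $i$th partition. Then $p_0$ is constant and $\|f_n-f_{p_k(n)}\|\le2^{-k}\beta$.

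As $n$ varies, $f_{p_i(n)}-f_{p_{i-1}(n)}$ takes at most $4^i$ values, each of norm at most $2^{1-i}\beta$. Bounding a maximum by a sum of squares gives
\[
\int\sup_n|\langle g_x,f_{p_i(n)}-f_{p_{i-1}(n)}\rangle|^2\,d\sigma\le4\alpha^2\beta^2 .
\]
Telescope over $i$. The term $f_{p_0}$ contributes at most $C\alpha\beta$, and the remainder at most $C2^{-k}\beta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Write $R=R_{\lambda_n}$. Let $(\phi_x,\psi_y)$ be either $(\phi_x^r,\psi_y^r)$ or $(\phi_x^{2r},\psi_y^{2r})$. We use the same $A$ and $B$ for both pairs.

\emph{Step 1: averaging along the flow.} We have $\psi_y-A\psi_y=Xg_y$, where
\[
g_y=-\int\kappa(z)\int_0^{z_1}\psi_y\circ\varphi_u\,du\,dz .
\]
By Lemma~\ref{lemma:bumps}(a), $\int|g_y|\,d\sigma'\le C\tau$ pointwise. Parts (a) and (b) of Lemma~\ref{lemma:R} then give
\[
\int|R(\psi_y-A\psi_y)|\,d\sigma'\le C\lambda_n\tau
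\]
pointwise. The same bound holds for $R^*(\phi_x-A\phi_x)$, integrated against $\sigma$. Since $\|\phi_x\|_1$ and $\|A\psi_y\|_1$ are bounded,
\[
\iint|\langle\phi_x,R\psi_y\rangle-\langle A\phi_x,RA\psi_y\rangle|\,d\sigma\,d\sigma'\le C\lambda_n\tau .
\]
The sum of the right side over $n\ge31j/32$ is at most $Cr^{31/32-15/16}=Cr^{1/32}$.

\emph{Step 2: passing to empty beams.} With $e'_y=B^*\psi_y-A\psi_y$,
\[
\langle B^*\phi_x,RB^*\psi_y\rangle-\langle A\phi_x,RA\psi_y\rangle
=\langle R^*e_x,A\psi_y\rangle+\langle B^*\phi_x,Re'_y\rangle .
\]
For every $n$, the right side is bounded in absolute value by
\[
2\langle e_x^\star,|A\psi_y|\rangle+2\langle|B^*\phi_x|,(e'_y)^\star\rangle .
\]
By parts (a) and (b) of Lemma~\ref{lemma:bumps}, this has integral at most $Cr^{1/32}$.

\emph{Step 3: cancellation.} It remains to estimate
\begin{multline*}
\langle B^*\phi^r_x,RB^*\psi^r_y\rangle-\langle B^*\phi^{2r}_x,RB^*\psi^{2r}_y\rangle\\
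=\langle B^*(\phi_x^r-\phi_x^{2r}),RB^*\psi_y^r\rangle+\langle R^*B^*\phi_x^{2r},B^*(\psi_y^r-\psi_y^{2r})\rangle .
\end{multline*}
For the first term, fix $y$ and apply Lemma~\ref{lemma:chaining} in $L^2(h\,dm)$ with
\[
f_n=R_{\lambda_n}B^*\psi_y^r,\qquad g_x=h^{-1}B^*(\phi_x^r-\phi_x^{2r}),\qquad k=2j .
\]
Its hypotheses hold, up to constant factors in $\alpha$ and $\beta$, by Lemmas~\ref{lemma:R}(d) and~\ref{lemma:bumps}(c). The resulting bound is
\[
C\big(jr^{1/24}+r^{7/8}\big)\le Cr^{1/32},
\]
uniformly in $y$. For the second term, exchange the roles of $x$ and $y$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:kernel}}
Let $r_j=2^{-j}$ and $j(n)=\lfloor32n/31\rfloor$. By Lemma~\ref{lemma:fine},
\[
\iint\big|K_{\lambda_n}-K_{\lambda_n}^{r_{j(n)}}\big|\,d\sigma\,d\sigma'\le C2^{-n/31}.
\]
These bounds are summable, so the integrand tends to zero almost everywhere.

Let $\Delta_j(x,y)$ be the supremum in Proposition~\ref{prop:scale}. That proposition shows that $\sum_j\Delta_j<\infty$ almost everywhere. Fix a large $j_0$. For large $n$, telescoping from $j_0$ to $j(n)$ gives
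\[
|K_{\lambda_n}-\Lambda|\le\big|K_{\lambda_n}-K_{\lambda_n}^{r_{j(n)}}\big|+\sum_{j>j_0}\Delta_j+\big|K_{\lambda_n}^{r_{j_0}}-\Lambda\big| .
\]
The last term tends to zero by \eqref{eq:coarse}. Let $n\to\infty$, and then let $j_0\to\infty$. \qed

\section{Asymptotic constants}\label{sec:constants}

We now prove Corollary~\ref{cor:constants}.

\paragraph*{\bf Irrational polygons and polyhedra} An infinite closed subgroup of $O(2)$ containing a reflection is all of $O(2)$. The mean of $|\langle v,n\rangle|$ over unit vectors $v$ is $2/\pi$ on the circle and $1/2$ on the sphere. So \eqref{eq:omegaQ} becomes
\[
\ell_\cR(z)=\frac{P}{\pi A}|z|\qquad\text{and}\qquad\ell_\cR(z)=\frac S{4V}|z|,
\]
respectively. Thus $\Omega_Q$ is a round ball of radius $\pi A/P$ or $4V/S$, and the first two formulas follow.

\paragraph*{\bf Regular polygons} Let $P_N$ have circumradius $1$, so that its area is $a_N=N\sin(\pi/N)\cos(\pi/N)$. The group $G_{P_N}$ permutes the normals up to sign, so the average in \eqref{eq:omegaQ} can be omitted. For a unit vector $z$, the sum $\frac12\sum_F|F|\,|\langle z,n_F\rangle|$ is the length of the projection of $P_N$ to $z^\perp$. Hence $\Omega_{P_N}$ is a rotated copy of $a_N(P_N-P_N)^\circ$, where $^\circ$ denotes the polar body. This gives
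\[
c_{P_N}=a_N\vol\big((P_N-P_N)^\circ\big).
\]

For $N$ even, $P_N-P_N=2P_N$. Its polar is a regular $N$-gon of inradius $1/2$, with area $\frac N4\tan(\pi/N)$.

For $N$ odd, $P_N-P_N$ is a regular $2N$-gon of inradius $1+\cos(\pi/N)$. Its polar has area $N\sin(\pi/N)/(1+\cos(\pi/N))^2$.

Multiplying by $a_N$ gives the stated values. \qed

\medskip
As a check, we get $c_{P_3}=3/2$ and $c_{P_4}=2$. These agree with the growth rates of balls in the hexagonal and square lattice graphs, whose vertices are the images of $y$ in the two tilings.

\end{document}
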